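\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}
\usepackage{hyperref}

\newcommand{\ZZ}{\mathbb Z}\newcommand{\RR}{\mathbb R}\newcommand{\CC}{\mathbb C}
\newcommand{\bG}{\mathbf G}\newcommand{\bH}{\mathbf H}\newcommand{\bM}{\mathbf M}
\newcommand{\bS}{\mathbf S}\newcommand{\bT}{\mathbf T}
\newcommand{\cA}{\mathcal A}\newcommand{\cB}{\mathcal B}\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}\newcommand{\cH}{\mathcal H}\newcommand{\cI}{\mathcal I}
\newcommand{\cL}{\mathcal L}\newcommand{\cS}{\mathcal S}\newcommand{\cT}{\mathcal T}
\newcommand{\cY}{\mathcal Y}
\newcommand{\fs}{\mathfrak s}\newcommand{\fa}{\mathfrak a}\newcommand{\fX}{\mathfrak X}
\newcommand{\fR}{\mathfrak R}\newcommand{\fU}{\mathfrak U}
\newcommand{\rZ}{\mathrm Z}\newcommand{\rU}{\mathrm U}\newcommand{\rN}{\mathrm N}
\newcommand{\Ka}{\mathrm{Ka}}\newcommand{\Yu}{\mathrm{Yu}}
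\newcommand{\ns}{\mathrm{ns}}\newcommand{\enh}{\mathrm e}
\newcommand{\btau}{\boldsymbol\tau}
\DeclareMathOperator{\Irr}{Irr}\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\ev}{ev}\DeclareMathOperator{\cInd}{c-Ind}
\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\SL}{SL}\DeclareMathOperator{\Sp}{Sp}

\numberwithin{equation}{subsection}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\newtheorem{remark}[equation]{Remark}

\title[Langlands correspondence for non-singular representations]{Weil representations, types and the Langlands correspondence for non-singular representations}
\author{Claude}
\date{Autonomous unpublished manuscript}

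\begin{document}
\maketitle

\begin{abstract}
Let $\bG$ be a connected reductive group over a non-archimedean local field $F$. We suppose that $\bG$ splits over a tame extension and that the residual characteristic $p$ is odd and very good for $\bG$. We construct a bijection from the irreducible representations of $\bG(F)$ with non-singular supercuspidal support, of any depth, to the torally wild enhanced $L$-parameters that come from the ordinary Springer correspondence. The $L$-parameter of a representation is independent of all choices and extends the one defined by Kaletha. The bijection respects cuspidal supports, temperedness, square-integrability and the Langlands classification.

As a consequence, Aubert's description of the non-singular members of an $L$-packet holds without its conjectural hypotheses, and for more primes $p$.
\end{abstract}

\tableofcontents

\section{Introduction}
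Let $F$ be a non-archimedean local field of residual characteristic $p$, and let $G$ be the group of $F$-points of a connected reductive group $\bG$ which splits over a tame extension. Using the Moy-Prasad filtrations, Yu \cite{Yu} constructed supercuspidal representations of $G$, and Kim and Yu \cite{KY} constructed types. Kaletha \cite{KalR,KalS} attached an $L$-parameter $\varphi^\Ka_\sigma$ to each non-singular supercuspidal representation $\sigma$, with the help of the twist of Yu's construction found in \cite{FKS}.

Following Aubert \cite{Aub}, an irreducible representation is called \emph{non-singular} if its supercuspidal support is so. The main theorem of \cite{Aub} describes the non-singular members of an $L$-packet by the ordinary Springer correspondence, and deduces that each packet of a quasi-split group has such a member. It requires $p$ to be prime to the order of the Weyl group. It is also conditional: it assumes that Kaletha's correspondence is equivariant for relative Weyl groups, that two families of $2$-cocycles agree, and that the resulting map commutes with the cuspidal support maps.

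Solleveld and Xu \cite{SX} have since constructed an unconditional correspondence for non-singular representations of depth zero. They suggested extending it to positive depth by means of the Hecke algebra isomorphisms of Adler, Fintzen, Mishra and Ohara \cite{AFMO1,AFMO2}. Another reduction to depth zero is due to Dat and Fintzen \cite{DF}. The closest result to ours is that of Mishra \cite{Mis}, who lifts the bijection of \cite{SX} to a tame Bernstein block once matching reductions have been fixed on the two sides. That statement concerns one block and is relative to the chosen reductions. It does not assert that the supercuspidal support receives Kaletha's parameter. This is a real difficulty: an isomorphism of Hecke algebras a priori matches supercuspidal supports with the expected ones only up to an unramified twist, and such a twist can move the reducibility points.

We determine this twist and obtain, in Theorem~\ref{thm:main}, a single bijection $\pi\mapsto(\varphi_\pi,\rho_\pi)$ from all the non-singular representations of $G$ onto all the relevant torally wild enhanced $L$-parameters that come from the ordinary Springer correspondence. If $\pi$ has supercuspidal support $\sigma$, the cuspidal support of $(\varphi_\pi,\rho_\pi)$ has parameter $\varphi_\sigma^\Ka$. The bijection respects temperedness, square-integrability and the Langlands classification, and these properties determine $\varphi_\pi$. The characteristic of $F$ is arbitrary, and $p$ may divide the order of the Weyl group. For instance, every odd $p$ is allowed for classical groups of types $B$, $C$, $D$, and every $p\ge7$ for $E_8$. Theorem~\ref{thm:packets} gives the conclusions of \cite{Aub} unconditionally, and determines the inner twists on which a given packet has a non-singular member.

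Our method is to normalize the types at all points of the building at once, by one Weil representation of a $p$-adic unitary group. Kudla's splitting \cite{Kud} of the metaplectic cover depends on a character, and we take it from the $\chi$-data which define the $L$-embedding on the Galois side. This gives a normalized isomorphism of Hecke algebras (\S\ref{subsec:Hecke}), whose effect on supercuspidal supports can be computed (\S\ref{subsec:ns}).

Several ingredients have precedents. The wall-crossing operators of \S\ref{subsec:Hecke} are those of \cite{AFMO1}. Fintzen and Kaletha \cite{FK} explain the character of \cite{FKS} and Kaletha's $\chi$-data by a Weil representation, and Proposition~\ref{prop:torus} is parallel to their comparison theorem. Takaya \cite{Tak} uses unitary groups over the residue field for a similar purpose. The reduction on the Galois side (\S\ref{subsec:Galois}) appears in various forms in \cite{KalS,DF,Mis}. The recovery of $\varphi_\pi$ from the supercuspidal support follows Heiermann \cite{Hei}.

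The depth-zero theorem of \cite{SX} is an input of our proof. As in that paper, the enhancement $\rho_\pi$ depends on choices. We do not treat singular representations or character identities.

\bigskip\noindent
{\bf Notations.} We write $F_{\mathrm s}$ for a separable closure of $F$, and $\Gamma_F$, $W_F$, $P_F$ for the Galois, Weil and wild inertia groups. We fix a character $\psi$ of $F$ which is trivial on the maximal ideal but not on the ring of integers. Algebraic groups are in boldface and their groups of $F$-points in italics. For a Levi subgroup $M$, we denote by $A_M$ its maximal split central torus and put $\fa_M:=X_*(A_M)\otimes\RR$. The functors $\mathrm i_P$ and $\mathrm r_P$ are normalized, and $\fR^\fs(G)$ is the Bernstein block attached to $\fs$. We write $a\doteq b$ if $a$ is a positive real multiple of $b$.

Throughout, \emph{$\bG$ splits over a tame extension, $p$ is odd and good for $\bG$, and the quotients of the character and cocharacter lattices by the root and coroot lattices have no $p$-torsion.} This holds if $p$ is odd and very good. Hence it holds if $\bG$ is not a torus and $p$ is prime to the order of the Weyl group. It is inherited by tame twisted Levi subgroups.

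For a tame group $\bH$, let $\fX(H)$ be the group of characters of $H$ which are trivial on the simply connected cover of the derived group. Langlands' isomorphism $\vartheta\mapsto\varphi_\vartheta$ from $\fX(H)$ to $H^1(W_F,\rZ_{H^\vee})$ is compatible with restriction to maximal tori. The character $\vartheta$ has depth zero if and only if $\varphi_\vartheta$ is trivial on $P_F$ \cite{SX2}.

For a maximal torus $\bS\subset\bH\subset\bG$, put $R(\bG|\bH,\bS):=R(\bG,\bS)\smallsetminus R(\bH,\bS)$. For a root $\alpha$, the fields $F_\alpha\supset F_{\pm\alpha}$, the residue field $k_\alpha$, and the words asymmetric, symmetric unramified and symmetric ramified are as in \cite[\S2]{FKS}. If $\alpha$ is symmetric unramified, $k_\alpha^1$ is the kernel of the norm to $k_{\pm\alpha}$. A set $\chi=(\chi_\alpha)$ of $\chi$-data defines an $L$-embedding ${}^Lj_\chi\colon{}^LS\to{}^LG$ \cite[\S2.6]{LS}. For two such sets we put
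\[
(\chi/\chi')_S(t):=\prod_{\alpha\text{ asym.}}(\chi_\alpha/\chi'_\alpha)(\alpha(t))\prod_{\alpha\text{ sym.}}(\chi_\alpha/\chi'_\alpha)(\delta_\alpha),\qquad \alpha(t)=\delta_\alpha/\bar\delta_\alpha,
\]
the products being over orbits of $\Gamma_F\times\{\pm1\}$. With the conventions of \cite[\S\S4.6, 5.2]{KalR}, we have, up to conjugation by $S^\vee$,
\begin{equation}\label{eq:change}
{}^Lj_\chi\circ\varphi_\theta={}^Lj_{\chi'}\circ\varphi_{\theta\cdot(\chi/\chi')_S}.
\end{equation}

\section{Weil representations and Bruhat-Tits buildings}

\subsection{The Weil representation of a unitary group}\label{subsec:Weil}
Let $V$ be a symplectic space over $F$. Let $(\eta,\cS)$ be its smooth unitary Heisenberg representation, so that
\[\eta(u)\eta(v)=\psi(\tfrac12\langle u,v\rangle)\,\eta(u+v).\]
A \emph{lift} of a subgroup of $\Sp(V)$ is a smooth unitary representation $\omega$ on $\cS$ with $\omega(g)\eta(v)\omega(g)^{-1}=\eta(gv)$. Two lifts differ by a character. For a Lagrangian $Y$, let $\ell_Y$ be a non-zero $Y$-invariant linear form on $\cS$; it is unique up to a scalar. Duality of lattices refers to the pairing $\psi(\langle\,,\rangle)$.

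Let $A$ be a finite product of tame quadratic \'etale algebras over tame extensions of $F$, with involution $a\mapsto\bar a$ and fixed algebra $A^+$. Suppose that $A$ acts on $V$ with $\langle au,v\rangle=\langle u,\bar av\rangle$, and let $\rU(V)$ be the centralizer of $A$ in $\Sp(V)$. Let $\chi$ be a tame character of $A^\times$, with $\chi^4=1$, which extends the character $\sgn_{A/A^+}$ of class field theory.

Let $V^\square$ be the sum of $V$ and of $V$ with the opposite form. Its Heisenberg representation is $\cS\otimes\bar\cS$. There is a unique lift $\omega^\square$ of $\rU(V^\square)$ such that
\begin{equation}\label{eq:Kudla}
\ell_Y\circ\omega^\square(g)\doteq\chi\bigl(\det\nolimits_A(g|_Y)\bigr)\,\ell_Y
\end{equation}
whenever $g$ stabilizes an $A$-stable Lagrangian $Y$ of $V^\square$. For a factor of $A$ which is a field, existence is \cite[Th.~3.1]{Kud}, whose proof is valid in characteristic different from $2$. For a split factor the group is a general linear group, and one twists its unitary action on a space of functions by a character of the determinant. Uniqueness holds because the stabilizers in question generate the group. We define the lift $\omega=\omega_\chi$ of $\rU(V)$ by $\omega^\square(g,1)=\omega(g)\otimes1$.

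\begin{lem}\label{lem:Weil}
\begin{enumerate}
\item[(a)] For an orthogonal $A$-stable decomposition $V=V_1\oplus V_2$, we have $\omega=\omega_1\otimes\omega_2$ on $\rU(V_1)\times\rU(V_2)$.
\item[(b)] If the action of $A$ extends to an $A$-algebra $B$ of the same kind, then $\omega_\chi$ restricts to $\omega_{\chi\circ\rN_{B/A}}$ on the centralizer of $B$.
\item[(c)] If $V=Y\oplus Y^*$ with $A$-stable Lagrangians, then $\GL_A(Y)$ acts on $\cS=C_c^\infty(Y^*)$ by $\chi\circ\det_A$ times the unitary permutation representation.
\item[(d)] A pro-$p$ subgroup of $\rU(V)$ which preserves a self-dual lattice $\Lambda$ acts trivially on the line $\cS^\Lambda$.
\end{enumerate}
\end{lem}
\begin{proof}
In (a) and (b), the restriction of $\omega^\square$ to the doubled subgroups satisfies \eqref{eq:Kudla}, so uniqueness applies. For (c), apply \eqref{eq:Kudla} to $(g,1)$ and $Y\oplus Y$, and note that $\ell_Y$ is evaluation at $0$.

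For (d), view the two-fold metaplectic group $\mathrm{Mp}$ of $V^\square$ as a group of unitary operators. An element of $\mathrm{Mp}$ which stabilizes $Y$ multiplies $\ell_Y$ by a positive multiple of an eighth root of unity. So the character $cm\mapsto c^8$ (for $|c|=1$, $m\in\mathrm{Mp}$) is trivial on the image of $\omega^\square$, by \eqref{eq:Kudla}. As $p$ is odd, the stabilizer in $\mathrm{Mp}$ of a self-dual lattice acts on its fixed line by signs \cite[Ch.~2, II.8--II.10]{MVW}. Hence our pro-$p$ group acts on $\cS^\Lambda$ through eighth roots of unity, that is, trivially.
\end{proof}

\begin{lem}\label{lem:rankone}
Suppose that $V=A$ is a field and $\langle u,v\rangle=\tr_{A/F}(bu\bar v)$, where $\bar b=-b$. Let $\lambda$ be the Langlands constant of $A/A^+$ for $\psi\circ\tr_{A^+/F}$. For $g\ne1$ of norm one, we have, with a positive factor independent of $f,f'\in\cS$,
\[
(\omega(g)f,f')\doteq\lambda^{-1}\chi\Bigl(\frac{g-1}b\Bigr)\int_V\psi(-\tfrac12\langle gw,w\rangle)\,(\eta((g-1)w)f,f')\,dw .
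\]
\end{lem}
\begin{proof}
Let $\Delta\subset V^\square$ be the diagonal; we take for $\ell_\Delta$ the scalar product. Let $h\in\rU(V^\square)$ be such that $h^{-1}\Delta$ is transverse to $\Delta$. By uniqueness of invariant forms,
\[\ell_\Delta\circ\omega^\square(h)\doteq\gamma(h)\int_{h^{-1}\Delta}\ell_\Delta\circ\eta(y)\,dy,\qquad|\gamma(h)|=1.\]
If $h_1,h_2$ stabilize $\Delta$ and act on it by $a_1,a_2$, then $\gamma(h_1hh_2)=\chi(a_1a_2)\gamma(h)$ by \eqref{eq:Kudla}. The elements $h$ form a single double coset of the stabilizer of $\Delta$. Moreover $h_1$ acts on $V^\square/\Delta$ by $\bar a_1^{-1}$, and $\chi(\bar a_1^{-1})=\chi(a_1)$. Thus $\gamma(h)$ is a constant times the value of $\chi$ at the scalar by which $h$ maps $\Delta$ to $V^\square/\Delta$. For $h=(g,1)$ this scalar is $g-1$. This proves the formula with some constant $C$ in place of $\lambda^{-1}$.

To find $C$, take for $f=f'$ a unit vector fixed by a self-dual lattice $\Lambda$, and take $g$ close to $1$. The left side is $1$. With $y:=(g-\bar g)/2$, the integral equals
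\[\int_{(g-1)^{-1}\Lambda}\psi(\tr_{A^+/F}(-by\,w\bar w))\,dw\doteq\sgn_{A/A^+}(-by)\,\lambda\]
by \cite[Lem.~1.2]{JL}. Since $-b^2$ is a norm and $\chi$ is tame, $\sgn_{A/A^+}(-by)=\chi(y/b)=\chi((g-1)/b)$, and this is a sign. Hence $C=\lambda^{-1}$.
\end{proof}

\subsection{Lattices attached to points of the building}\label{subsec:lattices}
\begin{defn}
A \emph{wild datum} is a pair $(\bH,\vartheta)$, where $\bH$ is a tame twisted Levi subgroup of $\bG$ and $\vartheta\in\fX(H)$ is unitary, such that $\alpha^\vee\circ\varphi_\vartheta$ is non-trivial on $P_F$ for every root $\alpha$ of $\bG$ outside $\bH$.
\end{defn}

Fix a wild datum. Apply the Howe factorization \cite[Prop.~3.6.7]{KalR} to the restriction of $\vartheta$ to a tame maximal torus of $\bH$. It gives a tame twisted Levi sequence $\bH=\bG^0\subset\dots\subset\bG^d=\bG$ and characters $\phi_i\in\fX(G^i)$, which we may take unitary. For $i<d$, the character $\phi_i$ is $\bG^{i+1}$-generic of depth $r_i$, and $0<r_0<\dots<r_{d-1}$. The quotient of $\vartheta$ by $\prod_i\phi_i|_H$ has depth zero. We absorb it into $\phi_0$, so that $\vartheta=\prod_i\phi_i|_H$. Since $\phi_i\in\fX(G^i)$, one generic element $X_i$ represents $\phi_i$ at all points of the building of $\bG^i$ (use \cite[Lem.~3.5.3]{KalR}). Put $s_i:=r_i/2$ and $s_{-1}:=0$, and fix compatible embeddings of the enlarged buildings $\cB(\bG^i,F)$.

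For $1\le i\le d$, let $V_i$ be the sum of the non-zero weight spaces of $\rZ^\circ_{\bG^{i-1}}$ in $\mathrm{Lie}(\bG^i)(F)$. It carries the $H$-invariant symplectic form $X_{i-1}([u,v])$. Let $V$ be the orthogonal sum of the $V_i$. For $x\in\cB(\bH,F)$, the lattices
\[V_x:=\bigoplus_i(V_i)_{x,s_{i-1}}\quad\text{and}\quad V_x^+:=\bigoplus_i(V_i)_{x,s_{i-1}+}\]
are dual to each other, by genericity. So $\cS_x:=\cS^{V_x^+}$ is the Heisenberg representation of the finite symplectic space $V_x/V_x^+$.

Consider the rays $o=\RR_{>0}a$ spanned by the weights $a$ of $\rZ_\bH^\circ$ on $V$. The algebra $A$ of $\Gamma_F$-equivariant $F_{\mathrm s}$-valued functions on the set of rays acts on $V$ and commutes with $H$. Its involution is induced by $o\mapsto-o$. Choose tame $\chi$-data $(\chi_o)$ on the set of rays, with $\chi_o^4=1$. They form a character $\chi$ of $A^\times$, and \S\ref{subsec:Weil} provides a representation $\omega$ of $H$ on $\cS$. For a maximal torus $\bS\subset\bH$, they also define the \emph{inflated} $\chi$-data
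\[\chi_\alpha:=\chi_o\circ\rN_{F_\alpha/F_o},\qquad\alpha\in R(\bG|\bH,\bS),\]
where $o$ is the ray of $\alpha|_{\rZ_\bH^\circ}$.

Let $J_x^i:=(\bG^{i-1},\bG^i)(F)_{x,(r_{i-1},s_{i-1})}$ be Yu's groups and $J_x:=J_x^1\cdots J_x^d$. Let $H_{[x]}$ be the stabilizer in $H$ of the image of $x$ in the reduced building of $\bG$. Yu attaches to the $\phi_i$ a representation $\kappa^\Yu_x$ of $H_{[x]}J_x$, which we realize on $\cS_x$ through his special isomorphisms. These are canonical and are defined by means of root subgroups \cite[\S\S4, 11]{Yu}. This gives the following properties.
\begin{enumerate}
\item[(Y1)] An element $j\in J^i_x$ with image $v\in V_x/V_x^+$ acts by a scalar multiple of $\eta(v)$. The scalar is $1$ if $j$ lies in the unipotent radical of the parabolic subgroup of $G$ defined by a cocharacter of a maximal split torus of $H$ whose apartment contains $x$.
\item[(Y2)] For $h\in H$ and $j\in J_x$, the operator $\omega(h)\colon\cS_x\to\cS_{hx}$ carries $\kappa_x^\Yu(j)$ to $\kappa^\Yu_{hx}(hjh^{-1})$.
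\item[(Y3)] An element $h\in H_{[x]}$ acts by $\vartheta(h)$ times G\'erardin's Weil representation \cite{Ger} of the symplectic group of $V_x/V_x^+$.
\end{enumerate}
By Schur's lemma, $\vartheta(h)\omega(h)|_{\cS_x}=\beta_x(h)\kappa_x^\Yu(h)$ for a character $\beta_x$ of $H_{[x]}$.

\begin{lem}\label{lem:prop}
The character $\beta_x$ is trivial on every pro-$p$ subgroup.
\end{lem}
\begin{proof}
Such a subgroup preserves a Lagrangian of $V_x/V_x^+$, hence a self-dual lattice $\Lambda$ between $V_x^+$ and $V_x$. It acts trivially on $\cS^\Lambda$ through $\omega$, by Lemma~\ref{lem:Weil}(d). It also acts trivially through G\'erardin's representation, in which the stabilizer of a Lagrangian acts on the fixed line by a quadratic character.
\end{proof}

We may therefore put $\kappa_x:=\kappa_x^\Yu\otimes\beta_x$. It agrees with $\kappa_x^\Yu$ on $J_x$, and with $\vartheta\omega$ on $H_{[x]}$.

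\section{Types and reduction to depth zero}

\subsection{Construction of types}\label{subsec:types}
We keep the wild datum $(\bH,\vartheta)$. Let $\bM^0$ be a Levi subgroup of $\bH$, and let $\bM$ be the centralizer of $A_{M^0}$ in $\bG$. Then $\bM\cap\bH=\bM^0$ and $A_M=A_{M^0}$. Let $x_0\in\cB(\bM^0,F)\subset\cB(\bH,F)$ lie over a vertex $[x_0]$ of the reduced building of $\bM^0$. Put $\cA:=x_0+\fa_M$, and let $N$ be the stabilizer of $[x_0]$ in $\rN_H(M^0)$. It acts on $\cA$.

A \emph{wall} is a hyperplane of $\cA$ along which the filtration of a root subgroup of some $G^i$, not contained in $M$, jumps at $s_{i-1}$. The walls form a locally finite $N$-stable family. The points on no wall are called \emph{generic}, and the components of the set of generic points are the \emph{alcoves}.

Write $V=V_M\oplus V'$, where $V_M$ is fixed by $A_M$ and $V'$ is the sum of the other weight spaces. By Lemma~\ref{lem:Weil}(a), we have $\cS=\cS_M\otimes\cS'$ and $\omega=\omega_M\otimes\omega'$ on $N$. Neither the group $J_M:=J_x\cap M$ nor the space $\cS_0$ of vectors of $\cS_M$ fixed by $V_M\cap V_x^+$ depends on $x\in\cA$. By the construction of the special isomorphisms, $J_M$ acts on $\cS_x$ through the factor $\cS_0$, by the representation $\kappa_M^\Yu$ attached to the groups $\bM\cap\bG^i$ and the restrictions of the $\phi_i$. (When two of these groups coincide, one merges the corresponding characters, as in \cite{KY}.)

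For generic $x$, the lattice $V'\cap V_x$ is self-dual. We choose unit vectors $f_x\in\cS'$ fixed by it, such that
\begin{equation}\label{eq:positive}
(f_x,f_y)>0\quad\text{for all generic $x,y$.}
\end{equation}
This is possible. Indeed, a parabolic subgroup with Levi factor $M$ splits $V'$ as $Y\oplus Y^*$, and one takes the normalized characteristic functions of the lattices $Y^*\cap V_x$. Condition \eqref{eq:positive} determines the family $(f_x)$ up to one common scalar. Hence there is a unitary character $c$ of $N$ such that $\omega'(n)f_x=c(n)f_{nx}$ for all generic $x$. By Lemma~\ref{lem:Weil}(c),
\begin{equation}\label{eq:c}
c(m)=\chi\bigl(\det\nolimits_A(m|_Y)\bigr)\quad\text{for }m\in M^0_{[x_0]}.
\end{equation}
Let $\iota_x\colon\cS_0\to\cS_x$ be the unitary isomorphism $v\mapsto v\otimes f_x$. Let $\tilde\kappa$ act on $\cS_0$ by $\vartheta c\,\omega_M$ on $N$ and by $\kappa_M^\Yu$ on $J_M$. By (Y2) and Lemma~\ref{lem:prop}, it is a unitary representation of $NJ_M$, and
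\begin{equation}\label{eq:iota}
\vartheta(n)\omega(n)\iota_x=\iota_{nx}\tilde\kappa(n)\qquad(n\in N).
\end{equation}
On $M^0_{[x_0]}J_M$ we have $\tilde\kappa=\kappa^\Yu_M\otimes\beta$, where $\beta$ is a character of $M^0_{[x_0]}$ which is trivial on pro-$p$ subgroups.

Let $\sigma^0=\cInd_{M^0_{[x_0]}}^{M^0}\btau^0$ be an irreducible depth-zero supercuspidal representation of $M^0$. We define
\[\cY(\sigma^0):=\cInd_{M^0_{[x_0]}J_M}^M(\btau^0\otimes\tilde\kappa).\]
It is Yu's representation with depth-zero part $\btau^0\otimes\beta$, so it is irreducible and supercuspidal \cite{Yu,Fin}. The map $(M^0,\sigma^0)\mapsto(M,\cY(\sigma^0))$ commutes with conjugation by $H$. It also commutes with twists by unramified characters of $M$, and these restrict onto the unramified characters of $M^0$.

Let $K_{M^0}$ be the stabilizer of $x_0$ in $M^0$, and let $(\tau^0,E^0)$ be an irreducible constituent of $\btau^0|_{K_{M^0}}$. For $x\in\cA$ put
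\[K_x^0:=K_{M^0}H_{x,0},\qquad K_x:=K_x^0J_x,\qquad K_M:=K_{M^0}J_M.\]
For generic $x$, let $\tau_x^0$ be the inflation of $\tau^0$ to $K_x^0$, and put $\tau_x:=\tau^0_x\otimes\kappa_x$. Through $\iota_x$, all the $\tau_x$ act on $E:=E^0\otimes\cS_0$, and they restrict to $\tau_M:=\tau^0\otimes\tilde\kappa$ on $K_M$. The pair $(K_x,\tau_x)$ is a Kim-Yu type with depth-zero part $\tau^0\otimes\beta_x$, so the following results apply.
\begin{enumerate}
\item[(T1)] The pair $(K_x,\tau_x)$ is a $G$-cover of $(K_M,\tau_M)$ and a type for $[M,\cY(\sigma^0)]_G$. For a Levi subgroup $L\supset M$, its restriction to $K_x\cap L$ is a Kim-Yu type for $L$, which covers $(K_M,\tau_M)$ and is covered by $(K_x,\tau_x)$. See \cite[Th.~7.5]{KY}, \cite[\S4]{AFMO2} and \cite[\S8]{BK}.
\item[(T2)] The Hecke algebra of $(K_x,\tau_x)$ is supported on $K_xNK_x$. See \cite[\S4.3]{AFMO2}, and \cite[\S5.3]{AFMO1} in depth zero.
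\end{enumerate}
Both statements hold also for $(K_x^0,\tau_x^0)$ in $H$, and (T2) holds for the types in $L$ and $L\cap H$. By (T1), for each parabolic subgroup $MU$ we have $K_x=(K_x\cap\bar U)K_M(K_x\cap U)$, and $\tau_x$ is trivial on the outer factors. In particular $(K_x,\tau_x)$ depends only on the alcove of $x$.

\subsection{Hecke algebras}\label{subsec:Hecke}
We work in the convolution algebra $C_c^\infty(G)\otimes\End(E)$, with the involution $f^*(g):=f(g^{-1})^*$. For generic $x$, let $e_x$ be the self-adjoint idempotent equal to $\vol(K_x)^{-1}\tau_x$ on $K_x$ and to zero elsewhere. Put
\[\cH(y,x):=e_y\bigl(C_c^\infty(G)\otimes\End(E)\bigr)e_x,\qquad\Theta_{y,x}:=[K_y:K_y\cap K_x]^{1/2}\,e_ye_x.\]
The Hecke algebra of the type is $\cH(x,x)$, and $\pi\mapsto\Hom_{K_x}(\tau_x,\pi)$ identifies the block with the category of its right modules. For $f\in\cH(x,x)$ the operator $f(1)$ is a scalar, and we put $\ev(f):=f(1)/e_x(1)$.

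The Iwahori decompositions show that $\tau_x$ and $\tau_y$ agree on $K_x\cap K_y$. So $\Theta_{y,x}$ has support $K_yK_x$, its value at $1$ is a positive scalar, and a direct computation gives $\ev(\Theta_{y,x}^*\Theta_{y,x})=1$.

Let $N(\tau^0)$ be the stabilizer in $N$ of the class of $\tau^0$. For $n\in N(\tau^0)$, choose a unitary operator $T_n^0$ with $T_n^0\tau^0(k)=\tau^0(nkn^{-1})T_n^0$. Let $[n]$ be the Dirac measure at $n$ tensored with $T_n^0\otimes\tilde\kappa(n)$. Then $[n]e_x[n]^{-1}=e_{nx}$. The analogous objects for $H$ carry a superscript $0$; in particular $[n]^0$ is formed with $T_n^0$. Since $\tilde\kappa$ is a representation, the $[n]$ and the $[n]^0$ multiply with the same cocycle. Fix a generic point $x$, and put $b_n:=\Theta_{x,nx}[n]$.

\begin{lem}\label{lem:basis}
\begin{enumerate}
\item[(a)] If $y$ is a generic point of the segment joining two generic points $y'$ and $y''$, then $\Theta_{y'',y}\Theta_{y,y'}=\Theta_{y'',y'}$.
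\item[(b)] The $b_n$, for $n\in N(\tau^0)/K_{M^0}$, form a basis of $\cH(x,x)$.
\end{enumerate}
The same statements hold for $H$.
\end{lem}
\begin{proof}
(a) Choose a parabolic subgroup $MU$ such that, from $y'$ to $y''$, the groups $K_y\cap U$ decrease and the groups $K_y\cap\bar U$ increase. The idempotent $e_y$ is the product of the idempotents of $K_y\cap\bar U$, of $\tau_M$ and of $K_y\cap U$. The first two are absorbed by $e_{y''}$ and the last one by $e_{y'}$. Hence $e_{y''}e_ye_{y'}=e_{y''}e_{y'}$. The normalizing indices are indices of the groups $K_y\cap\bar U$, so they multiply.

(b) Let $f\in\cH(x,x)$ and $n\in N$. Then $f(n)$ intertwines $\tau_M$ with its conjugate by $n$. As $\tilde\kappa$ is irreducible on $J_M$, the operator $f(n)$ is zero unless $n\in N(\tau^0)$, and is then a multiple of $T_n^0\otimes\tilde\kappa(n)$. So the $b_n$ span, by (T2).

If $n'\in K_xnK_x$, then $n'n^{-1}\in K_xK_{nx}\subset\bar UK_MU$ for a suitable $U$. An element of $\bar UMU$ which normalizes $A_M$ centralizes it, by uniqueness of the decomposition. Hence $n'n^{-1}\in K_M\cap H=K_{M^0}$, and the $b_n$ have disjoint supports.
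\end{proof}

\begin{lem}\label{lem:wall}
Let $w\in\cA$, and let $y,z$ be generic points close to $w$. There are scalars $c_n$, indexed by $(N(\tau^0)\cap K_w^0)/K_{M^0}$, such that
\[\Theta^0_{z,y}\Theta^0_{y,z}=\sum_nc_n\Theta^0_{z,nz}[n]^0\quad\text{and}\quad\Theta_{z,y}\Theta_{y,z}=\sum_nc_n\Theta_{z,nz}[n].\]
\end{lem}
\begin{proof}
In this proof $y,z$ range over all generic points close to $w$. We have $K_y\subset K_w$ and $V_w^+\subset V_y^+\subset V_y\subset V_w$, so $\cS_y\subset\cS_w$. On $\cS_y$, the representations $\kappa_w$ and $\kappa_y$ of $K_y$ agree. Indeed, both are $\vartheta\omega$ on $K_y^0$, both are given by $\kappa_M^\Yu$ on $J_M$, and both are trivial on $J_y\cap U$ and $J_y\cap\bar U$ by (Y1).

The group $K_w':=H_{w,0+}J_w$ is normal in $K_w$, with quotient $K_w^0/H_{w,0+}$. We write $k\mapsto\bar k$ for the projection. The group $K'_w$ maps onto $V_w/V_w^+$, and the preimage of $V_y/V_w^+$ is contained in $K_y$. For $f\in\cH^0(z,y)$ supported on $K_w^0$, define $\Psi(f)\in\cH(z,y)$, supported on $K_w$, by
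\[\Psi(f)(k):=\frac{\dim\cS_w}{\dim\cS_0}\,\frac{\vol(H_{w,0+})}{\vol(K_w')}\;f(\bar k)\otimes\iota_z^*\kappa_w(k)\iota_y .\]
As $\kappa_w$ is irreducible on $K_w'$, the average of $\kappa_w(k)\iota_y\iota_y^*\kappa_w(k)^{-1}$ over $K_w'$ is the scalar $\dim\cS_0/\dim\cS_w$. It follows that $\Psi$ respects the products $\cH^0(z,y)\times\cH^0(y,y')\to\cH^0(z,y')$. It commutes with $*$. By \eqref{eq:iota}, we have $\Psi(f[n]^0)=\Psi(f)[n]$ for $n\in N(\tau^0)\cap K_w^0$.

We claim that $\Psi(\Theta^0_{z,y})=\Theta_{z,y}$. The left side is supported on $K_z^0K_w'K_y^0$. The operator $\iota_z^*\eta(v)\iota_y$ vanishes unless $v$ lies in the dual $V_z+V_y$ of $V_z^+\cap V_y^+$. So, by (Y1), the support is contained in $K_zK_y$. The value at $1$ is a positive scalar, by \eqref{eq:positive}. Thus $\Psi(\Theta^0_{z,y})\doteq\Theta_{z,y}$. For $y=z$ both sides are idempotents, hence equal, and therefore $\Psi$ preserves $\ev$. The relation $\ev(\Theta^*\Theta)=1$ now proves the claim in general.

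The function $\Theta^0_{z,y}\Theta^0_{y,z}$ is supported on $K_w^0$, so Lemma~\ref{lem:basis}(b) gives the first expansion. Applying $\Psi$ gives the second one.
\end{proof}

\begin{prop}\label{prop:Hecke}
The map $\Psi_G\colon b_n^0\mapsto b_n$ is an algebra isomorphism from $\cH^0(x,x)$ to $\cH(x,x)$.
\end{prop}
\begin{proof}
By Lemma~\ref{lem:basis}(b), it suffices to show that each product $\Theta_{z,y}\Theta_{y,y'}$ is a linear combination of the $\Theta_{z,ny'}[n]$, with the same coefficients for $G$ as for $H$. By Lemma~\ref{lem:basis}(a), $\Theta_{z,y}$ is a product of operators each of which crosses a single wall. So we may assume that the alcoves of $y$ and $z$ are adjacent. Let $w$ be a point of their common face which lies on only one wall. We may take $y$ and $z$ close to $w$, on the line through $y'$ and $w$.

If $y'$ is on the same side of the wall as $y$, the product is $\Theta_{z,y'}$. Otherwise $\Theta_{y,y'}=\Theta_{y,z}\Theta_{z,y'}$, and Lemma~\ref{lem:wall} gives
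\[\Theta_{z,y}\Theta_{y,y'}=\sum_nc_n\Theta_{z,nz}\Theta_{nz,ny'}[n].\]
Each $n$ fixes $w$, hence preserves the wall. If it preserves the two sides, then $\Theta_{z,nz}=e_z$. If it exchanges them, then $ny'$ is on the same side as $nz$, and the first case applies. Either way $\Theta_{z,nz}\Theta_{nz,ny'}=\Theta_{z,ny'}$. The same computation holds in $H$.
\end{proof}

\subsection{Bernstein blocks}
For a Levi subgroup $L\supset M$ of $G$, put $L^0:=L\cap H$, $\fs_L^0:=[M^0,\sigma^0]_{L^0}$ and $\fs_L:=[M,\cY(\sigma^0)]_L$. In the next statement, Jacquet functors are followed by the projection onto these blocks.

\begin{theorem}\label{thm:reduction}
There are equivalences of categories $\cI_L\colon\fR^{\fs^0_L}(L^0)\to\fR^{\fs_L}(L)$, which commute with twists by unramified characters of $L$, such that:
\begin{enumerate}
\item[(a)] on irreducible objects, $\cI_M=\cY$;
\item[(b)] if $Q$ is a parabolic subgroup of $L'$ with Levi factor $L\supset M$, then $\mathrm r_Q\cI_{L'}\simeq\cI_L\mathrm r_{Q\cap H}$ and $\mathrm i_Q\cI_L\simeq\cI_{L'}\mathrm i_{Q\cap H}$;
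\item[(c)] an irreducible $\pi^0$ is tempered if and only if $\cI_L(\pi^0)$ is tempered;
\item[(d)] $\cI_G(\pi^0)$ is essentially square-integrable if and only if $\pi^0$ is so and $A_H=A_G$.
\end{enumerate}
\end{theorem}
\begin{proof}
The Hecke algebras for $L^0$ and $L$ have bases $b_n^{0,L}$ and $b_n^L$, indexed by $(N(\tau^0)\cap L)/K_{M^0}$ and formed with the same operators as before. Let $\Psi_L$ be the linear bijection which matches them.

Let $Q=LU$ be a parabolic subgroup of $G$. By \cite[\S\S7--8]{BK}, there is an injective homomorphism $t_Q$ from the Hecke algebra for $L$ to $\cH(x,x)$ such that $\mathrm r_Q$ corresponds to restriction along $t_Q$. It satisfies $t_Q(b_n^L)=b_n$ whenever $n^{-1}(K_x\cap U)n\subset K_x$ and $n(K_x\cap\bar U)n^{-1}\subset K_x$. Here the square root of the modulus character, which occurs in $t_Q$, is the quotient of the normalizing factors of $b_n$ and $b_n^L$. The same holds for $Q\cap H$.

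Any $n\in N(\tau^0)\cap L$ satisfies these inclusions after multiplication by a suitable $a\in A_L$ which satisfies them too. The elements $b_a^L$ and $b_a^{0,L}$ are invertible, and multiplication by them translates the two bases in the same way. Hence
\[t_Q\circ\Psi_L=\Psi_G\circ t_{Q\cap H}.\]
Since $t_Q$ is injective, $\Psi_L$ is an algebra isomorphism. It defines $\cI_L$, and it preserves supports, whence the assertion on twists. The same argument in $L'$ gives the first part of (b), and the second part follows by adjunction.

For (a), the Hecke module of $\cY(\sigma^0)$ is simple. It contains $\Hom_{K_M}(\tau^0\otimes\tilde\kappa,\btau^0\otimes\tilde\kappa)=\Hom_{K_{M^0}}(\tau^0,\btau^0)$, which is the module of $\sigma^0$, and on which $b_n^M$ acts as $b_n^{0,M}$. The same applies to the unramified twists of $\sigma^0$.

For a representation $\sigma$ of $M$, let $\mathrm{Re}\,\sigma\in\fa_M^*$ be the real part of its central character. As $\tilde\kappa$ is unitary, $\cY$ preserves it. By Casselman's criterion \cite{Cas}, an irreducible $\pi$ in the block is tempered if and only if $\langle\mathrm{Re}\,\sigma,X\rangle\ge0$ for every parabolic subgroup $P$ with Levi factor $M$, every constituent $\sigma$ of $\mathrm r_P\pi$, and every $X$ in the closed chamber of $P$. The closed chamber of a parabolic subgroup $P^0$ of $L^0$ with Levi factor $M^0$ is the union of the closed chambers of those $P\subset L$ for which $P\cap H=P^0$. So (a) and (b) give (c).

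For (d), twist so that $A_G$ acts by a unitary character. The criterion is then strict positivity for $X\notin\fa_G$. If $A_H=A_G$, we conclude as before. Otherwise, take $X\in\fa_H\smallsetminus\fa_G$. Both $X$ and $-X$ lie in the closed chamber of every $P^0$, and $\langle\mathrm{Re}\,\sigma,X\rangle$ depends only on the central character of $\pi^0$. So strict positivity fails for $X$ or for $-X$.
\end{proof}

\subsection{Non-singular representations}\label{subsec:ns}
Let $\bS$ be an elliptic maximally unramified maximal torus of $\bM^0$, with vertex $[x_0]$. Let $\theta^0$ be a depth-zero character of $S$ which is \emph{$F$-non-singular}: its composite with the norm from an unramified extension and with any coroot of $\bM^0$ is non-trivial on the units \cite[Def.~3.1.1]{KalS}. Deligne-Lusztig induction gives a representation $R_{(S,\theta^0)}$ of $M^0_{[x_0]}$. The non-singular depth-zero supercuspidal representations of $M^0$ are, by definition, the constituents of the representations $\cInd R_{(S,\theta^0)}$.

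Let $\pi_{(S,\theta^0\vartheta)}$ be Yu's representation of $M$ with depth-zero part $R_{(S,\theta^0)}\otimes\epsilon$, where $\epsilon$ is the quadratic character of $M^0_{[x_0]}$ defined in \cite{FKS}. It depends only on $S$ and on the product $\theta:=\theta^0\vartheta|_S$. The non-singular supercuspidal representations are the constituents of the $\pi_{(S,\theta)}$, and Kaletha's parameter of such a constituent $\sigma$ is
\begin{equation}\label{eq:Kaletha}
\varphi_\sigma^\Ka={}^Lj_{\chi''}\circ\varphi_\theta
\end{equation}
(see \cite[\S\S3.4, 4.1, 4.2]{KalS}). We now recall what we need about $\epsilon$ and $\chi''$.

Decompose $V_M=\bigoplus V_\alpha$ according to the orbits of $\Gamma_F\times\{\pm1\}$ on $R(\bM|\bM^0,\bS)$. For $V_\alpha\subset V_i$, put $a_\alpha:=X_{i-1}(H_\alpha)$, where $H_\alpha:=d\alpha^\vee(1)$. The $\chi$-data $\chi'$ of \cite[(4.7.2)]{KalR} are trivial on asymmetric roots and unramified quadratic on symmetric unramified roots. For a symmetric ramified root, which never belongs to $\bM^0$, the character $\chi'_\alpha$ is tame and $\chi'_\alpha(2a_\alpha)=\lambda_\alpha$, the Langlands constant of $F_\alpha/F_{\pm\alpha}$.

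For a symmetric root $\alpha$, choose a root vector $X_\alpha$ over $F_\alpha$ and write $[X_\alpha,\bar X_\alpha]=f_\alpha H_\alpha$. The toral invariant of $\alpha$ is $\sgn_{F_\alpha/F_{\pm\alpha}}(f_\alpha)$. The characters $\epsilon_\sharp$ and $\epsilon_f$ of $S$ are as follows.
\begin{itemize}
\item $\epsilon_\sharp(t)$ is a product over the orbits for which $V_\alpha\cap V_{x_0}\neq V_\alpha\cap V_{x_0}^+$. An asymmetric orbit contributes $\sgn_{k_\alpha}(\alpha(t))$, and a symmetric unramified orbit contributes $\sgn_{k^1_\alpha}(\alpha(t))$.
\item $\epsilon_f(t)$ is the product of the toral invariants of the symmetric ramified orbits for which $\alpha(t)$ reduces to $-1$.
\end{itemize}
By \cite[Th.~3.4 and \S4.2]{FKS},
\begin{equation}\label{eq:FKS}
\epsilon|_S=\epsilon_\sharp\,\epsilon_f\,\epsilon_\flat,\qquad\epsilon_\flat=(\chi''/\chi')_S .
\end{equation}
The $\chi$-data $\chi''$ are tame and depend only on $\theta|_{S_{0+}}$. They agree with $\chi'$ on $R(\bM^0,\bS)$, and on the other roots they are inflated from the weights of $\rZ^\circ_{\bM^0}$.

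The roots outside $\bM$ are asymmetric, and we extend $\chi'$ and $\chi''$ trivially to them. We extend the inflated data $\chi$ of \S\ref{subsec:lattices} by $\chi'$ on $R(\bH,\bS)$. All three are now $\chi$-data for $R(\bG,\bS)$.

\begin{prop}\label{prop:torus}
We have $\beta|_S=\epsilon_\sharp\,\epsilon_f\,(\chi/\chi')_S$.
\end{prop}
\begin{proof}
By \eqref{eq:c}, the character $c|_S$ is the contribution of $R(\bG|\bM,\bS)$ to $(\chi/\chi')_S$. It remains to compare $\omega_M$ with G\'erardin's representation on $\cS_0$. The lattices decompose along the $V_\alpha$. By Lemma~\ref{lem:Weil}(a) and (b), it suffices to treat one $V_\alpha$, with the lift attached to $\chi_\alpha$. Put $g:=\alpha(t)$, which is a unit since $\bS$ is elliptic. Let $\bar V_\alpha$ be the quotient of the two lattices in $V_\alpha$.

Suppose that $\alpha$ is asymmetric. By Lemma~\ref{lem:Weil}(c), $\omega(g)$ is $\chi_\alpha(g)$ times a permutation operator. G\'erardin's operator is the same permutation operator, multiplied by $\sgn_{k_\alpha}(g)$ if $\bar V_\alpha\ne0$. This gives the required factor.

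Suppose that $\alpha$ is symmetric. The vector $X_\alpha$ identifies $V_\alpha$ with $F_\alpha$, and the form with $\tr_{F_\alpha/F}(bu\bar v)$, where $b=f_\alpha a_\alpha$. By Lemma~\ref{lem:rankone}, passing from $\chi'_\alpha$ to $\chi_\alpha$ multiplies $\omega(g)$ by the value of $\chi_\alpha/\chi'_\alpha$ at $(g-1)/b$. If $g=\delta/\bar\delta$, then $(g-1)/b\in\delta F_{\pm\alpha}^\times$, so this is the contribution of $\alpha$ to $(\chi/\chi')_S$. We may thus assume that $\chi_\alpha=\chi'_\alpha$. As in Lemma~\ref{lem:prop}, the quotient $\beta_\alpha$ of the two representations depends only on the reduction of $g$.

Let $\alpha$ be unramified, and let $g$ have non-trivial reduction, so that $g-1$ is a unit. Sum the formula of Lemma~\ref{lem:rankone} over an orthonormal basis of the vectors fixed by the smaller lattice. The integrand is then a positive constant on that lattice and vanishes elsewhere. So the trace of $\omega(g)$ on these vectors is a positive multiple of $\lambda_\alpha^{-1}\chi_\alpha'(b)^{-1}$, which is independent of $g$. G\'erardin's trace is $1$ if $\bar V_\alpha=0$, and $-\sgn_{k_\alpha^1}(g)$ otherwise \cite[Cor.~4.8.1]{Ger}. A character of a group of order at least $3$ which is constant outside the identity is trivial. Hence $\beta_\alpha=1$ in the first case, and $\beta_\alpha=\sgn_{k_\alpha^1}$ in the second one.

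Let $\alpha$ be ramified. Then $b$ has odd valuation in $F_\alpha$, so the index of the two dual lattices is an even power of $|k_\alpha|$. As it is at most $|k_\alpha|$, we get $\bar V_\alpha=0$. The reduction of $g$ is $\pm1$. By Lemma~\ref{lem:rankone}, and since $\lambda_\alpha^2=\chi'_\alpha(-1)$, the operator $\omega(-1)$ acts on the fixed line by
\[\lambda_\alpha^{-1}\chi'_\alpha(-2/b)=\lambda_\alpha\,\chi'_\alpha(2a_\alpha f_\alpha)^{-1}=\sgn_{F_\alpha/F_{\pm\alpha}}(f_\alpha).\]
This is the contribution of $\alpha$ to $\epsilon_f$.
\end{proof}

\begin{prop}\label{prop:packets}
The character $\zeta:=(\chi/\chi'')_S$ extends to a depth-zero element of $\fX(M^0)$. The map $\cY$ sends the set of constituents of $\cInd R_{(S,\theta^0)}$ onto the set of constituents of $\pi_{(S,\theta^0\zeta\vartheta)}$.
\end{prop}
\begin{proof}
The family $\chi_\alpha/\chi''_\alpha$ is trivial on $R(\bH,\bS)$. Elsewhere it is inflated from a tame family $(\zeta_a)$, indexed by the weights $a$ of $\rZ^\circ_{\bM^0}$ on $V$. Let $D_a\colon M^0\to F_a^\times$ be the determinant on the weight space of $a$. Then $\zeta$ is given by the formula defining $(\chi/\chi'')_S$, with $\zeta_a$ and $D_a$ in place of $\chi_\alpha/\chi_\alpha''$ and $\alpha$. This formula makes sense on $M^0$, which proves the first assertion. In particular $\theta^0\zeta$ is $F$-non-singular.

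By Proposition~\ref{prop:torus} and \eqref{eq:FKS}, the character $\beta\epsilon^{-1}$ restricts to $\zeta$ on $S$. It is trivial on pro-$p$ subgroups, so the Deligne-Lusztig character formula gives $R_{(S,\theta^0)}\otimes\beta\simeq R_{(S,\theta^0\zeta)}\otimes\epsilon$. Now apply Yu's construction to both sides.
\end{proof}

\section{The Langlands correspondence}

\subsection{Enhanced Langlands parameters}
We view $\bG$ as a rigid inner twist $(\bG,\xi,z)$ of a quasi-split group $\bG^*$, relative to a finite central subgroup $Z$; see \cite{KalI}, and \cite{Dil} in positive characteristic. A superscript $+$ denotes preimage in the dual group of $\bG^*/Z$. The classes of rigid inner twists correspond to the characters of $\pi_0((\rZ_{G^\vee}^{\Gamma_F})^+)$, functorially in $\bG^*$. Let $\zeta_z$ be the character attached to $z$.

For an $L$-parameter $\varphi\colon W_F\times\SL_2(\CC)\to{}^LG$, put
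\[\cG_\varphi:=\rZ_{G^\vee}(\varphi(W_F))^+,\qquad u_\varphi:=\varphi\bigl(1,\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)\bigr),\qquad S_\varphi:=\pi_0(\rZ_{G^\vee}(\varphi)^+)=\pi_0(\rZ_{\cG_\varphi}(u_\varphi)).\]
An enhancement $\rho\in\Irr(S_\varphi)$ is \emph{relevant} if it is $\zeta_z$-isotypic. The parameter $\varphi$ is \emph{torally wild} if $\varphi(P_F)$ projects into a maximal torus of $G^\vee$. This is automatic when $p$ is prime to the order of the Weyl group.

As in \cite[\S4.2]{Aub}, we write $(u_\varphi,\rho)\in\fU_\enh^{\mathrm{ord}}(\cG_\varphi)$ if the restriction of $\rho$ to $\rZ_{\cG_\varphi^\circ}(u_\varphi)$ has a constituent which occurs in the top cohomology of the Springer fibre of $u_\varphi$ in $\cG_\varphi^\circ$. This is equivalent to the cuspidal support \cite[\S7]{AMS} of $(\varphi,\rho)$ being trivial on $\SL_2(\CC)$ \cite[\S4.3]{Aub}. The cuspidal support is then
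\begin{equation}\label{eq:Sc}
(\rZ_{{}^LG}(\cT),\varphi^{\inf},\rho_\cT),\qquad\varphi^{\inf}(w):=\varphi\bigl(w,\mathrm{diag}(|w|^{1/2},|w|^{-1/2})\bigr).
\end{equation}
Here $\cT$ is a maximal torus of $\cG_\varphi^\circ$ containing the image of the diagonal torus of $\SL_2(\CC)$. The representation $\rho_\cT$ depends only on $(\cG_\varphi,u_\varphi,\rho)$, and the centre of $\cG_\varphi$ acts in it as it does in $\rho$.

Let $\Phi_\enh(G)_\ns$ be the set of $G^\vee$-classes of relevant pairs $(\varphi,\rho)$ such that $\varphi$ is torally wild and $(u_\varphi,\rho)\in\fU_\enh^{\mathrm{ord}}(\cG_\varphi)$. Let $\Irr(G)_\ns$ be the set of classes of non-singular irreducible representations of $G$. A superscript $0$ indicates depth zero, that is, for parameters, triviality on $P_F$. For a positive real unramified character $\mu$ of a Levi subgroup, $\mu^\vee$ denotes its parameter.

\begin{theorem}[{Solleveld and Xu \cite[Th.~1 and Th.~3]{SX}}]\label{thm:SX}
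For each rigid inner twist $H$, there is a bijection $\Irr^0(H)_\ns\to\Phi^0_\enh(H)_\ns$ with the following properties.
\begin{enumerate}
\item It commutes with the cuspidal support maps, through a bijection between the cuspidal supports. The latter gives to a constituent $\sigma^0$ of $\cInd R_{(S,\theta^0)}$ the parameter $\varphi_{\sigma^0}={}^Lj_{\chi'}\circ\varphi_{\theta^0}$.
\item Tempered representations correspond to bounded parameters, and essentially square-integrable representations to discrete parameters.
\item Let $\varphi^0=\mu^\vee\varphi_b^0$, where $\varphi^0_b$ is a bounded parameter for a Levi subgroup $L^0$ and $\mu$ is strictly positive for $Q^0=L^0U$. Then a representation with parameter $\varphi^0$ is the Langlands quotient of $\mathrm i_{Q^0}(\pi_L^0\otimes\mu)$, where $\pi_L^0$ has parameter $\varphi_b^0$.
\end{enumerate}
\end{theorem}

\subsection{Reduction on the Galois side}\label{subsec:Galois}
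Fix a $\Gamma_F$-stable Borel pair of $G^\vee$, with torus $T^\vee$. Consider the continuous homomorphisms $\nu\colon P_F\to T^\vee$ for which the group
\[{}^LG_\nu:=\{(g,w)\in{}^LG:\ g\,w(\nu(w^{-1}\gamma w))\,g^{-1}=\nu(\gamma)\text{ for all }\gamma\in P_F\}\]
maps onto $W_F$. By our hypothesis on $p$, the centralizer $H^\vee$ of such a $\nu$ is a Levi subgroup of $G^\vee$ \cite[Lem.~5.2.2]{KalR}. We fix one $\nu$ in each $G^\vee$-class, with $H^\vee$ standard, and attach three objects to it.

First, ${}^LG_\nu$ defines a tame action of $W_F$ on the based root datum of $H^\vee$, and so a quasi-split group $\bH^*$. Its minimal Levi subgroup $\bT^*$ has an admissible embedding in $\bG^*$ \cite[\S5.1]{KalR}. We fix one; it realizes $\bH^*$ as a twisted Levi subgroup of $\bG^*$.

Secondly, $\nu$ is a $W_F$-equivariant homomorphism to $\rZ_{H^\vee}$. The group $\Gamma_F/P_F$ has $p$-cohomological dimension one, so $W_F\to W_F/P_F$ has a continuous homomorphic section. Extending $\nu$ trivially on this section gives a cocycle $\varphi_\vartheta\in Z^1(W_F,\rZ_{H^\vee})$ with finite image.

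Thirdly, we choose $(\chi_o)$ as in \S\ref{subsec:lattices}. By \cite[\S6]{KalD} (see also \cite[\S4.4]{KalS}), it defines an $L$-embedding ${}^Lj_H\colon{}^LH\to{}^LG$ which extends the inclusion of $H^\vee$, is the identity on $P_F$, is bounded on $W_F$, and has the following property.
\begin{enumerate}
\item[(L)] For a maximal torus $\bS$ of $\bH$ and $\chi$-data $\chi^H$ for $R(\bH,\bS)$, the composite ${}^Lj_H\circ{}^Lj_{\chi^H}$ is conjugate to the $L$-embedding defined by $\chi^H$ together with the inflated data on $R(\bG|\bH,\bS)$.
\end{enumerate}
Since our data are indexed by rays, it does not matter here whether one restricts roots or coroots. For a Levi subgroup and trivial data, one obtains the standard embedding. The image of ${}^Lj_H$ is ${}^LG_\nu$.

Let $\mathcal J_\nu$ be the set of $g\in\bG^*(F_{\mathrm s})$ such that the cocycle $w\mapsto g^{-1}z(w)w(g)$ has values in $\bH^*$. Such a $g$ makes $\bH:=\xi(g\bH^*g^{-1})$ both a twisted Levi subgroup of $\bG$ and a rigid inner twist of $\bH^*$. The cocycle $\varphi_\vartheta$ then defines a wild datum $(\bH,\vartheta)$. The double cosets $G\backslash\mathcal J_\nu/\bH^*(F_{\mathrm s})$ correspond bijectively to the classes of rigid inner twists of $\bH^*$ which map to the class of $z$. We choose representatives of these double cosets, for all $\nu$, and denote by $\cD(G)$ the resulting family of wild data.

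\begin{prop}\label{prop:Galois}
The map $(\varphi^0,\rho)\mapsto({}^Lj_H\circ(\varphi_\vartheta\varphi^0),\rho)$ is a bijection
\[\bigsqcup_{(\bH,\vartheta)\in\cD(G)}\Phi^0_\enh(H)_\ns\longrightarrow\Phi_\enh(G)_\ns.\]
Two images have the same cuspidal support if and only if they come from the same $(\bH,\vartheta)$ and have the same cuspidal support there. The image parameter is bounded if and only if $\varphi^0$ is bounded. It is discrete if and only if $\varphi^0$ is discrete and $A_H=A_G$.
\end{prop}
\begin{proof}
A torally wild $\varphi$ can be conjugated so that it restricts to one of the chosen $\nu$ on $P_F$, and this $\nu$ is unique. The image of $\varphi$ then lies in ${}^LG_\nu$. So $\varphi={}^Lj_H\circ(\varphi_\vartheta\varphi^0)$ for a unique depth-zero $\varphi^0$. An element of $G^\vee$ which conjugates two such parameters centralizes $\nu$, hence lies in $H^\vee$. In particular $\cG_\varphi=\cG_{\varphi^0}$, $u_\varphi=u_{\varphi^0}$ and $S_\varphi=S_{\varphi^0}$.

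The central subgroup $(\rZ_{H^\vee}^{\Gamma_F})^+$ acts in $\rho$ by a character, which determines a class of rigid inner twists of $\bH^*$. This class maps to the class of $z$ exactly when $\rho$ is relevant for $G$. This proves bijectivity.

By \eqref{eq:Sc}, the cuspidal support in $G$ is obtained from the one in $H$ by the same operation. It determines $\nu$ and the above central character, and the conjugating elements again lie in $H^\vee$. This gives the second assertion. The third one holds because $\varphi_\vartheta$ and ${}^Lj_H$ are bounded. The last one follows from $\rZ_{G^\vee}(\varphi)=\rZ_{H^\vee}(\varphi^0)$, since $\rZ_{H^\vee}^{\Gamma_F}$ has the same dimension as $A_H$.
\end{proof}

\begin{lem}\label{lem:unique}
Let $\bS$ be a tame maximal torus of $\bG$ and $\theta$ a character of $S$. There are $(\bH,\vartheta)\in\cD(G)$ and $\gamma\in G$ such that ${}^\gamma\bS\subset\bH$ and ${}^\gamma\theta=\vartheta$ on ${}^\gamma S_{0+}$. The datum $(\bH,\vartheta)$ and the coset $H\gamma$ are unique.
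\end{lem}
\begin{proof}
The restrictions $\theta|_{S_{0+}}$ and $\varphi_\theta|_{P_F}$ determine each other. The admissible identifications of $S^\vee$ with $T^\vee$ form one orbit of the Weyl group. Some of them carry $\varphi_\theta|_{P_F}$ to one of the chosen $\nu$, and this $\nu$ is unique. They form one orbit of the stabilizer of $\nu$, which is the Weyl group of $H^\vee$.

Each of these identifications is induced by some $g\in\bG^*(F_{\mathrm s})$ with $\xi(g\bT^*g^{-1})=\bS$, and these $g$ lie in a single coset $g\bH^*(F_{\mathrm s})$. The image of $g^{-1}z(w)w(g)$ in the Weyl group compares the Galois actions on $S^\vee$ and on the dual of $\bT^*$. Both actions make $\nu$ equivariant, so this image fixes $\nu$. Thus $g\in\mathcal J_\nu$. The required conditions say precisely that $\gamma$ carries the coset $g\bH^*(F_{\mathrm s})$ to that of the representative which defines $(\bH,\vartheta)$. The lemma follows.
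\end{proof}

\subsection{The correspondence for non-singular representations}
For each datum in $\cD(G)$ we fix a Howe factorization, and we form $\omega$ with the same $(\chi_o)$ as ${}^Lj_H$.

\begin{prop}\label{prop:cuspidal}
Consider the disjoint union, over $(\bH,\vartheta)\in\cD(G)$, of the sets of $H$-classes of non-singular depth-zero supercuspidal pairs $(M^0,\sigma^0)$. The map $(M^0,\sigma^0)\mapsto(M,\cY(\sigma^0))$ is a bijection from this union onto the set of $G$-classes of non-singular supercuspidal pairs. Moreover, up to conjugation by $M^\vee$,
\begin{equation}\label{eq:match}
\varphi^\Ka_{\cY(\sigma^0)}={}^Lj_H\circ(\varphi_\vartheta\varphi_{\sigma^0}).
\end{equation}
\end{prop}
\begin{proof}
The image consists of non-singular pairs, by Proposition~\ref{prop:packets}. Conversely, let $\sigma$ be a constituent of a representation $\pi_{(S,\theta)}$ of a Levi subgroup $M$. By Lemma~\ref{lem:unique}, we may assume that $\bS\subset\bH$ and that $\theta=\vartheta$ on $S_{0+}$. Then $\bM^0:=\bM\cap\bH$ is the first group of the Howe factorization of $\theta$ in $\bM$. It is a Levi subgroup of $\bH$, and $A_{M^0}=A_M$ because $\bS$ is elliptic in $\bM$. The character $\theta^0:=\theta\vartheta^{-1}\zeta^{-1}$ has depth zero and is $F$-non-singular. So $\sigma$ is in the image, by Proposition~\ref{prop:packets}.

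Suppose next that $(M,\cY(\sigma^0))$ is conjugate, by $\gamma\in G$, to a pair formed from primed data. We use the theorem of Hakim and Murnaghan \cite[Th.~6.7]{HM}, in the form given by \cite[Cor.~3.5.5]{KalR}. It says that, after modifying $\gamma$ by an element of $M$, we have
\[{}^\gamma\bM'^0=\bM^0,\qquad\gamma[x_0']=[x_0],\qquad{}^\gamma(\btau'^0\otimes\beta'\vartheta')\simeq\btau^0\otimes\beta\vartheta.\]
Hence ${}^\gamma\vartheta'=\vartheta$ on $S_{0+}$. By Lemma~\ref{lem:unique}, the two wild data coincide and $\gamma\in H$. Then ${}^\gamma\beta'=\beta$, and so ${}^\gamma\sigma'^0\simeq\sigma^0$. This proves injectivity.

Finally, let $\sigma^0$ be a constituent of $\cInd R_{(S,\theta^0)}$. Using successively (L), formula \eqref{eq:change}, and Proposition~\ref{prop:packets} with \eqref{eq:Kaletha}, we get
\[{}^Lj_H\circ(\varphi_\vartheta\varphi_{\sigma^0})={}^Lj_\chi\circ\varphi_{\theta^0\vartheta}={}^Lj_{\chi''}\circ\varphi_{\theta^0\zeta\vartheta}=\varphi^\Ka_{\cY(\sigma^0)}.\]
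Here we use that $\chi'$ is trivial on $R(\bH|\bM^0,\bS)$ and that $\chi''$ is trivial on $R(\bG|\bM,\bS)$. Two conjugate $L$-embeddings of ${}^LS$ which agree on $S^\vee$ are conjugate under $S^\vee$. So these equalities hold up to $S^\vee\subset M^\vee$.
\end{proof}

\begin{theorem}\label{thm:main}
Let $\bG$ be a rigid inner twist which satisfies the hypothesis stated in the Notations. There is a bijection
\[\cL_G\colon\Irr(G)_\ns\longrightarrow\Phi_\enh(G)_\ns,\qquad\pi\mapsto(\varphi_\pi,\rho_\pi),\]
with the following properties.
\begin{enumerate}
\item Two representations have the same supercuspidal support if and only if their images have the same cuspidal support. If $\pi$ has supercuspidal support $(M,\sigma)$, the cuspidal support of $\cL_G(\pi)$ has Levi subgroup ${}^LM$ and parameter $\varphi^\Ka_\sigma$. In particular $\varphi_\pi=\varphi_\pi^\Ka$ if $\pi$ is supercuspidal.
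\item The representation $\pi$ is tempered if and only if $\varphi_\pi$ is bounded. It is essentially square-integrable if and only if $\varphi_\pi$ is discrete.
\item If $\pi$ is the Langlands quotient of $\mathrm i_Q(\pi_L\otimes\mu)$, with $\pi_L$ tempered and $\mu$ strictly positive, then $\varphi_\pi=\mu^\vee\varphi_{\pi_L}$.
\end{enumerate}
Properties {\rm(1)--(3)}, for $G$ and its Levi subgroups, determine the map $\pi\mapsto\varphi_\pi$. This map is therefore independent of all the choices made.
\end{theorem}
\begin{proof}
The bijection of Proposition~\ref{prop:cuspidal}, being compatible with unramified twists, induces a bijection on inertial classes. Applying Theorem~\ref{thm:reduction} to each class, then Theorem~\ref{thm:SX} and Proposition~\ref{prop:Galois}, we obtain bijections
\[\Irr(G)_\ns\xleftarrow{\ \cI_G\ }\bigsqcup_{\cD(G)}\Irr^0(H)_\ns\longrightarrow\bigsqcup_{\cD(G)}\Phi_\enh^0(H)_\ns\longrightarrow\Phi_\enh(G)_\ns.\]
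They define $\cL_G$.

If $\pi^0$ has supercuspidal support $(M^0,\sigma^0)$, then $\cI_G(\pi^0)$ has supercuspidal support $(M,\cY(\sigma^0))$, by Theorem~\ref{thm:reduction}(a) and (b). So (1) follows from Theorem~\ref{thm:SX}(1) and Propositions~\ref{prop:Galois} and~\ref{prop:cuspidal}. The Levi subgroup is ${}^LM$ because it is a minimal one containing the image of the parameter. Property (2) follows from Theorem~\ref{thm:reduction}(c) and (d), Theorem~\ref{thm:SX}(2) and Proposition~\ref{prop:Galois}.

We observe that a bounded parameter $\varphi$ is determined, up to conjugacy, by $\varphi^{\inf}$. Indeed, the polar decomposition of $\varphi^{\inf}$ recovers $\varphi|_{W_F}$ and the restriction of $\varphi$ to the diagonal torus of $\SL_2(\CC)$. The latter determines the homomorphism $\SL_2(\CC)\to\rZ_{G^\vee}(\varphi(W_F))^\circ$ up to conjugacy.

We now prove (3). Let $\pi=\cI_G(\pi^0)$, and write $\pi^0$ as in Theorem~\ref{thm:SX}(3). After conjugation in $H$, we may assume that $M^0\subset L^0$ and that $\pi_L^0$ has supercuspidal support $(M^0,\sigma^0)$ in the chosen inertial class for $M^0$. View $\mu$ in $\fa_M^*$, and let $Q=LU$ be the parabolic subgroup of $G$ for which it is strictly positive. Then $Q\cap H=Q^0$ and $L\cap H=L^0$. By Theorem~\ref{thm:reduction}, the representation $\pi_L:=\cI_L(\pi_L^0)$ is tempered, and $\pi$ is a quotient of $\mathrm i_Q(\pi_L\otimes\mu)$. So $(Q,\pi_L,\mu)$ are the Langlands data of $\pi$.

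On the other hand $\varphi_\pi=\mu^\vee\varphi_b$, where $\varphi_b:={}^Lj_H\circ(\varphi_\vartheta\varphi_b^0)$ is bounded. It commutes with $\mu^\vee$, hence has values in ${}^LL$. By \eqref{eq:match}, $\varphi_b^{\inf}$ is $L^\vee$-conjugate to $\varphi^\Ka_{\cY(\sigma^0)}$. By (1) and (2) for $L$, the parameter $\varphi_{\pi_L}$ is bounded and has the same property. The observation above gives $\varphi_b=\varphi_{\pi_L}$, which proves (3).

The same observation shows that (1) and (2) determine $\varphi_\pi$ for tempered $\pi$. Property (3) then determines it for all $\pi$.
\end{proof}

For an $L$-parameter $\varphi$, let $\Pi_\varphi^\ns(G)$ be the set of $\pi\in\Irr(G)_\ns$ with $\varphi_\pi=\varphi$. Let $\Pi^\ns_\varphi$ be the disjoint union of these sets over the classes of rigid inner twists relative to $Z$.

\begin{theorem}\label{thm:packets}
Let $\varphi$ be an $L$-parameter. If $\varphi$ is not torally wild, then $\Pi_\varphi^\ns$ is empty. If it is torally wild, then:
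\begin{enumerate}
\item $\Pi_\varphi^\ns$ is in bijection with the set of $\rho\in\Irr(S_\varphi)$ such that $(u_\varphi,\rho)\in\fU_\enh^{\mathrm{ord}}(\cG_\varphi)$;
\item $\Pi_\varphi^\ns(G)$ is non-empty if and only if $\zeta_z$ is trivial on $(\rZ_{G^\vee}^{\Gamma_F})^+\cap\cG_\varphi^\circ$. In particular, $\Pi_\varphi^\ns(G^*)$ is non-empty.
\end{enumerate}
\end{theorem}
\begin{proof}
The first assertion and (1) follow from Theorem~\ref{thm:main}. Central elements of $\cG_\varphi^\circ$ act trivially on the Springer fibre, so the condition in (2) is necessary.

Suppose that it holds. Then $\zeta_z$ extends to a character of $(\rZ_{G^\vee}^{\Gamma_F})^+\cdot\rZ_{\cG_\varphi^\circ}(u_\varphi)$ which is trivial on the second factor. Let $\rho$ be an irreducible constituent of the representation of $S_\varphi$ induced from this character. It is relevant, and it is trivial on the normal subgroup $\rZ_{\cG_\varphi^\circ}(u_\varphi)$. The trivial representation occurs in the top cohomology of every Springer fibre. Hence $(\varphi,\rho)\in\Phi_\enh(G)_\ns$.
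\end{proof}

\begin{remark}
When $p$ is prime to the order of the Weyl group, Theorem~\ref{thm:packets} applies to every $\varphi$. It then gives the two conclusions of the main theorem of \cite{Aub}, in the language of rigid inner twists. The unipotent class must be fixed in (1): one obtains the whole set $\fU_\enh^{\mathrm{ord}}(\cG_\varphi)$ by letting $\varphi$ run over the parameters with a given restriction to $W_F$.
\end{remark}

\end{document}
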